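\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newenvironment{pf}{\paragraph{{\sc Proof}}}{\qed\par\medskip}

\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\renewcommand{\O}{\mathcal O}
\newcommand{\IC}{\mathbb C}
\newcommand{\IN}{\mathbb N}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\ten}{\otimes}
\newcommand{\vp}{\varpi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\title{A Kazhdan--Wenzl theorem for symmetrisable Kac--Moody algebras}
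\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be an indecomposable, symmetrisable Kac--Moody algebra. We consider semisimple tensor categories with the fusion rules of the integrable highest weight $\g$--modules. If one $6j$--symbol per simple root is non--zero, we prove that such a category is that of integrable modules over a quantum group of $\g$, twisted by a $3$--cocycle. The non--vanishing is automatic for braided categories, which we classify by quadratic forms on the weight lattice. It is also automatic for rigid $C^*$--tensor categories when $\g$ is finite--dimensional.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

Let $\g$ be a symmetrisable Kac--Moody algebra. Its category $\O$ can be deformed in two ways. One may pass to the Drinfeld--Jimbo quantum group, or keep the modules and alter the constraints by means of an associator. Etingof and Kazhdan showed that the two deformations are equivalent \cite{EK1,EK6}. Appel and Toledano Laredo showed that this equivalence respects restriction to Levi subalgebras \cite{AT}. For finite--dimensional $\g$, the equivalence goes back to Drinfeld \cite{Dr} and, for numerical values of the parameter, to Kazhdan and Lusztig \cite{KL}.

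These results are proved either order by order in a formal parameter, or by analysing the KZ equations. They leave a more basic question open: is there \emph{any} tensor category with the fusion rules of $\g$ other than those given by quantum groups? In this paper, we answer it for all braided categories, for all unitary ones, and for all others subject to an explicit non--vanishing condition.

\subsection{}

The question was settled for rigid categories and $\g=\mathfrak{sl}_n$ by Kazhdan and Wenzl \cite{KW}, with a unitary version due to Jordans \cite{Jo}. Tuba and Wenzl treated braided categories with the fusion rules of the orthogonal and symplectic groups \cite{TW}; see also \cite{Co}, and \cite{MW} for results in type $\mathsf G_2$. These works study the endomorphisms of the tensor powers of a small generating object, by methods specific to each type. That a compact connected group is determined, among such groups, by its fusion rules is due to McMullen and Handelman \cite{Mc,Ha}. We are not aware of a classification for the remaining exceptional types, or for any infinite--dimensional $\g$.

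\subsection{}\label{ss:main}

Assume that $\g$ is indecomposable, and let $Q\subset P$ be its root and weight lattices. A \emph{category of type $\g$} is a semisimple tensor category over $\IC$ whose simple objects $V_\lambda$ are labelled by the dominant weights, and multiply as the irreducible $\g$--modules do (see \S\ref{ss:type}). No duals are assumed to exist.

Let $V=V_{\vp_i}$ be a fundamental object, and $p$ the projection of $V\ten V$ onto its unique summand $V_{2\vp_i-\alpha_i}$. The operators $p\ten1$ and $1\ten p$ act on the two--dimensional space $\Hom(V_{3\vp_i-\alpha_i},V^{\ten3})$. Let $w_i$ be the trace of their product. We call the category \emph{non--degenerate} if $w_i\neq0$ for every $i$. Some such condition is needed, since crystals form a category of type $\g$ with $w_i=0$.

The integrable modules over a multiparameter quantum group form a non--degenerate category $\O_K$ of type $\g$, which depends on a \emph{quantum datum} $K$ (\S\ref{ss:data}). Its associativity constraint can be multiplied by any $3$--cocycle $\tau$ on $P/Q$. Our main result is that there are no other examples.

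\begin{theorem}
Let $\C$ be a non--degenerate category of type $\g$.
\begin{enumerate}
\item There are a quantum datum $K$, a cocycle $\tau\in Z^3(P/Q,\IC^\times)$, and a tensor equivalence $\C\simeq\O_K^\tau$ which preserves the labels of simple objects.
\item If $\g$ is finite--dimensional, then $\C\simeq(\Rep U_q\g)^\tau$ for some $\tau$ and some $q$ which is either equal to $1$, or not a root of unity.
\end{enumerate}
\end{theorem}

\subsection{}\label{ss:braided}

If $\C$ is braided, let $\theta_\C(\lambda)$ be the scalar by which the braiding of $V_\lambda\ten V_\lambda$ acts on the summand $V_{2\lambda}$. By a quadratic form on $P$ we mean a function $\nu\mapsto r(\nu,\nu)$, where $r:P\times P\to\IC^\times$ is a bicharacter. Write $\nu_i$ for the value of $\nu\in P$ on the $i$th simple coroot. A quadratic form $\theta$ is \emph{admissible} if
\[\theta(\alpha_i+\nu)=\theta(\alpha_i)^{\nu_i+1}\,\theta(\nu)\]
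for all $i$ and $\nu$, and if either all the $\theta(\alpha_i)$ are equal to $1$, or none of them is a root of unity.

\begin{theorem}
Any braided category of type $\g$ is non--degenerate, and is braided equivalent to some $\O_K$ with its $R$--matrix. The assignment $\C\mapsto\theta_\C$ is a bijection between such categories, up to braided equivalences preserving labels, and admissible quadratic forms on $P$.
\end{theorem}

For example, the KZ equations with irrational parameter $\hbar$ define a braided category of type $\g$ with $\theta(\lambda)=e^{\pi\sqrt{-1}\,\hbar(\lambda,\lambda)}$. So does the quantum group at $q=e^{\pi\sqrt{-1}\,\hbar}$. The theorem therefore recovers their equivalence on integrable modules, from the monodromy on highest weight vectors alone.

\subsection{}\label{ss:unitary}

Our third result concerns the representation categories of compact quantum groups.

\begin{theorem}
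If $\g$ is finite--dimensional, any rigid $C^*$--tensor category of type $\g$ is non--degenerate, and is tensor equivalent to $(\Rep U_q\g)^\tau$ for some $q>0$ and some $\tau$.
\end{theorem}

Outside type $\mathsf A$, we do not know whether rigidity alone implies non--degeneracy. For rigid categories which are neither braided nor unitary, Theorem \ref{ss:main} therefore reduces the classification to the non--vanishing of the $w_i$, but does not complete it.

\subsection{}

We now describe the proof of Theorem \ref{ss:main}. The \emph{fiber functor} is
\[\F(X)=\bigoplus_{\nu\in P}\ \varinjlim_\lambda\ \Hom(V_{\lambda+\nu},X\ten V_\lambda).\]
It is modelled on the functor of \cite{EK1}, with large simple objects in place of Verma modules. Chevalley generators $E_i,F_i$ act on it through the summands $V_{\lambda+\mu-\alpha_i}\subset V_\lambda\ten V_\mu$. The use of such limits and of these summands is due to Kazhdan and Lusztig \cite{KL} (see also \cite{NT1}), and the filtration of \S\ref{ss:filtration} abstracts the triangularity of fusion operators \cite{EV}.

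In \cite{KL,NT1} the objects are $\g$--modules to begin with, and the relations are verified by solving hypergeometric equations. Neither input is available here, and three arguments replace them.
\begin{itemize}
\item The failure of $\F(V_\lambda)$ to have the classical character is additive in $\lambda$ to leading order. It is also bounded, and therefore zero.
\item The commutator $[E_i,F_i]$ is given by a translation invariant kernel of rank two on $P\times P$. This forces it to be a $q$--integer.
\item Integrability forces the parameters of different nodes to match.
\end{itemize}

\subsection{Outline of the paper}

Section \ref{s:qg} describes the categories $\O_K$. In Section \ref{s:rank1}, we study the rank one subquotients of a category of type $\g$. We construct the fiber functor in Section \ref{s:fiber}, the Chevalley generators in Section \ref{s:gen}, and the tensor structure in Section \ref{s:tensor}, which completes the proof of Theorem \ref{ss:main}. Theorems \ref{ss:braided} and \ref{ss:unitary} are proved in Sections \ref{s:br} and \ref{s:un} respectively.

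\section{Quantum groups and their fusion rules}\label{s:qg}

This section fixes notation and describes the categories $\O_K$. Its results are essentially known.

\subsection{Fusion rules}\label{ss:fusion}

Let $(a_{ij})_{i,j\in I}$ be an indecomposable, symmetrisable generalised Cartan matrix. Fix a lattice $P$ of finite rank, linearly independent elements $\alpha_i\in P$, and linear forms $\nu\mapsto\nu_i\in\IZ$ with $(\alpha_j)_i=a_{ij}$. We assume given $\vp_j\in P$ with $(\vp_j)_i=\delta_{ij}$. Let $\g$ be the corresponding Kac--Moody algebra. In finite type, $P$ is taken to be the weight lattice.

Let $Q_+\subset Q$ be the monoid and the group generated by the $\alpha_i$, and $P_+\cong\IN^I\times\IZ^b$ the monoid of dominant weights. We write $\lambda\gg0$ if all $\lambda_i$ are sufficiently large. Fix an additive map $\hgt:P\to\IQ$ with $\hgt(\alpha_i)=1$ for all $i$.

Let $L(\lambda)$, $\lambda\in P_+$, be the irreducible $\g$--modules, and $L$ a direct sum of such in category $\O$. The presentation of $L(\lambda)$ \cite[Cor. 10.4]{Ka} gives the standard formula
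\begin{equation}\label{eq:PRV}
[L\ten L(\lambda):L(\lambda+\nu)]=\dim\{x\in L_\nu\,|\,\mathsf e_i^{\lambda_i+1}x=0\text{ for all }i\},
\end{equation}
where $\mathsf e_i$ are the raising generators of $\g$. This multiplicity is at most $\dim L_\nu$, with equality for $\lambda\gg0$.

The module $L(\lambda)\ten L(\mu)$ contains its \emph{Cartan component} $L(\lambda+\mu)$ once, and all its other constituents have lower highest weights. It contains $L(\lambda+\mu-\alpha_i)$ once if $\lambda_i,\mu_i>0$. If $\lambda_i\mu_i=0$, it contains no $L(\lambda+\mu-n\alpha_i)$ with $n>0$.

\subsection{Categories of type $\g$}\label{ss:type}

\begin{definition}
A category of type $\g$ is a semisimple, $\IC$--linear monoidal category $\C$ with simple objects $V_\lambda$, $\lambda\in P_+$, such that
\begin{enumerate}
\item $\Hom(V_\lambda,V_\mu)=\delta_{\lambda\mu}\IC$. The objects of $\C$ are the direct sums $\bigoplus V_\lambda^{n_\lambda}$, where the $n_\lambda$ are finite and vanish outside a finite union of sets $\mu-Q_+$.
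\item The tensor product commutes with these sums, and $V_0$ is the unit.
\item $[V_\lambda\ten V_\mu:V_\nu]=[L(\lambda)\ten L(\mu):L(\nu)]$ for all $\lambda,\mu,\nu$.
\end{enumerate}
\end{definition}

In finite type the sums in (1) are finite. Set $\ch X=\sum n_\lambda\ch L(\lambda)$, and $V_\lambda=0$ if $\lambda\notin P_+$. We suppress associativity constraints from the notation.

The category $\C$ is graded by $P/Q$. For $\tau\in Z^3(P/Q,\IC^\times)$, the \emph{twist} $\C^\tau$ is obtained by multiplying the associativity constraint by $\tau$. Twisting does not change the $w_i$.

\subsection{Quantum data}\label{ss:data}

Set $(n)_s=(s^n-1)/(s-1)$ for $s\neq1$, and $(n)_1=n$.

\begin{definition}
A quantum datum $K$ is a family of characters $K_i,K_i':P\to\IC^\times$, $i\in I$, such that, with $s_i=K_i(\alpha_i)$,
\begin{itemize}
\item[(Q1)] $K_i(\alpha_j)K_j'(\alpha_i)=1$ for all $i,j$;
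\item[(Q2)] $K_i(\nu)=s_i^{\nu_i}K_i'(\nu)$;
\item[(Q3)] either all $s_i$ are equal to $1$, or none of them is a root of unity.
\end{itemize}
\end{definition}

Functions on $P$ act diagonally on any $P$--graded vector space. A \emph{$K$--module} is such a space, with operators $E_i,F_i$ of degrees $\alpha_i,-\alpha_i$ satisfying
\begin{equation}\label{eq:chev}
[E_i,F_j]=\delta_{ij}k_i,\qquad\text{where}\quad k_i(\nu)=K_i'(\nu)\,(\nu_i)_{s_i}.
\end{equation}
The tensor product of $K$--modules is defined by
\[\Delta(E_i)=E_i\ten K_i+1\ten E_i,\qquad\Delta(F_i)=F_i\ten1+K_i'\ten F_i.\]
A vector is \emph{singular} if it is killed by all the $E_i$. Let $L_K(\lambda)$ be the irreducible $K$--module generated by a singular vector $v_\lambda$ of weight $\lambda$, and $v_\lambda^*$ the dual weight covector. Let $\O_K$ be the category of direct sums of the $L_K(\lambda)$, $\lambda\in P_+$, subject to condition (1) of \S\ref{ss:type}.

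The conditions (Q1)--(Q2) imply that $s_i^{a_{ij}}=s_j^{a_{ji}}$. If $d_i$ are coprime positive symmetrisers, the Drinfeld--Jimbo quantum group corresponds to $K_i(\nu)=K_i'(\nu)^{-1}=q^{d_i\nu_i}$, for which $s_i=q^{2d_i}$. In finite type, the $s_i$ are always of this form.

\subsection{Twisting}\label{ss:twist}

The following is a variant of the twisting procedure in \cite{NY}.

\begin{lemma}
Let $K,\widetilde K$ be quantum data with the same $s_i$. The tensor category of $K$--modules is equivalent to a twist of that of $\widetilde K$--modules. The equivalence and its tensor structure are obtained by rescaling on weight spaces.
\end{lemma}

\begin{pf}
Let $\sigma$ be a bicharacter on $P$. Replace $E_i$ by $E_i\,\sigma(-,\alpha_i)$ and $F_i$ by $\sigma(\alpha_i,\alpha_i)F_i\,\sigma(\alpha_i,-)^{-1}$. This multiplies both $K_i$ and $K_i'$ by $\sigma(-,\alpha_i)/\sigma(\alpha_i,-)$. It is a tensor equivalence, whose tensor structure multiplies $x\ten y$ by $\sigma(\operatorname{wt}x,\operatorname{wt}y)$.

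Define a bicharacter $\chi$ on $Q\times P$ by $\chi(\alpha_i,-)=K_i/\widetilde K_i=K_i'/\widetilde K_i'$. By (Q1), it is alternating on $Q\times Q$. Since $\IC^\times$ is divisible, a suitable $\sigma$ reduces us to the case when $\chi$ is trivial on $Q\times Q$.

If a $K$--module has weights in the coset $c\in P/Q$, dividing $F_i$ by $\chi(\alpha_i,c)$ then gives a $\widetilde K$--module. Choose representatives $\hat c\in P$ of the cosets. For modules with weights in $c$ and $c'$, the map $x\ten y\mapsto\chi(\operatorname{wt}x-\hat c,c')\,x\ten y$ identifies the two tensor products. These maps are associative up to the $3$--cocycle $\chi(\hat c+\hat c'-\widehat{c+c'},c'')$.
\end{pf}

\subsection{Integrable modules}\label{ss:reps}

\begin{theorem}
Let $K$ be a quantum datum, and $\mu,\eta\in P_+$.
\begin{enumerate}
\item $\ch L_K(\mu)=\ch L(\mu)$.
\item $\O_K$ is closed under tensor products. It is therefore a category of type $\g$.
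\item For $M\in\O_K$, the map $1\ten v_\mu^*$ identifies the singular vectors of weight $\eta$ in $M\ten L_K(\mu)$ with $\{x\in M_{\eta-\mu}\,|\,F_i^{\eta_i+1}x=0\text{ for all }i\}$.
\item If $K_i=r(\alpha_i,-)^{-1}$ and $K_i'=r(-,\alpha_i)$ for a bicharacter $r$ on $P$, then $\O_K$ has a braiding such that
\begin{equation}\label{eq:R}
c(x\ten v_\mu)=r(\operatorname{wt}x,\mu)\,v_\mu\ten x.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{pf}
If all $s_i=1$, (1)--(3) follow from Lemma \ref{ss:twist} and the corresponding facts for $\g$ \cite[Ch. 10]{Ka}. The braiding in (4) is then $x\ten y\mapsto r(\operatorname{wt}x,\operatorname{wt}y)\,y\ten x$.

Otherwise, the objects of $\O_K$ are modules over the multiparameter quantum group in which the $E_i$ and the $F_i$ generate Nichols algebras. For this algebra we use the quasi--$R$--matrix, the quantum Casimir operator, and the complete reducibility of integrable modules in category $\O$. See \cite[Ch. 4, 6, 32]{Lu}, and \cite{ARS} for the present range of parameters. Complete reducibility gives the first assertion of (2), and the quasi--$R$--matrix gives (4).

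The Casimir operator shows the following. Let $G$ be a nowhere vanishing function on $\mu+Q$ with $G(\nu)=s_i^{\nu_i}G(\nu-\alpha_i)$. If $L_K(\nu)$ is a subquotient of the Verma module of highest weight $\mu$, then $G(\nu)=G(\mu)$. Choose a homomorphism $\val:\IC^\times\to\IQ$ with all $\val(s_i)>0$. The numbers $\val(s_i)$ symmetrise the Cartan matrix, and applying $\val$ gives the classical identity $|\nu+\rho|^2=|\mu+\rho|^2$.

Let $H$ be the character of the Verma module $M(0)$. The Nichols algebra is free over $\IC[F_i]$ and satisfies the quantum Serre relations. The quotient of $M(0)$ by the submodule generated by $F_iv_0$ therefore has character $(1-e^{-\alpha_i})H$, and is integrable in the $i$th direction. It follows that $e^\rho H^{-1}$ is anti--invariant under the Weyl group $W$. The proof of \cite[Thm. 10.4]{Ka} now gives
\[\ch L_K(\mu)=H\sum_{w\in W}\varepsilon(w)e^{w(\mu+\rho)-\rho}.\]
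The case $\mu=0$ shows that $H$ has its classical value, which proves (1).

Finally, singular vectors in $M\ten L_K(\mu)$ correspond to maps from the restricted dual of $L_K(\mu)$ to $M$ which commute with the $E_i$. By complete reducibility, this dual is presented by the relations $E_i^{\mu_i+1}v_\mu^*=0$. This proves (3), since $\Ker E_i^{\mu_i+1}=\Ker F_i^{\eta_i+1}$ on $M_{\eta-\mu}$ by the rank one theory.
\end{pf}

The usual Temperley--Lieb relation in rank one shows that, in $\O_K$,
\begin{equation}\label{eq:w}
w_i=s_i/(1+s_i)^2.
\end{equation}

\section{Rank one subquotients}\label{s:rank1}

Let $\C$ be a category of type $\g$. In this section, we normalise the morphisms attached to the summands $V_{\lambda+\mu}$ and $V_{\lambda+\mu-\alpha_i}$ of $V_\lambda\ten V_\mu$. We fix $i\in I$, and set $\alpha=\alpha_i$, $\vp=\vp_i$ and $R=\{\lambda\in P_+\,|\,\lambda_i>0\}$.

\subsection{The category $\C_i$}

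Choose non--zero morphisms $m_{\lambda,\mu}:V_\lambda\ten V_\mu\to V_{\lambda+\mu}$, and let $\iota_{\lambda,\mu}$ be their unique sections. Set $\sigma_{\lambda,\mu}=\iota_{\mu,\lambda}\circ m_{\lambda,\mu}$.

Let $V_\lambda\odot V_\mu$ be the sum of the constituents of $V_\lambda\ten V_\mu$ with highest weight in $\lambda+\mu-\IN\alpha$. The discarded constituents do not contribute to the corresponding part of a longer tensor product. The associativity constraint therefore restricts to $\odot$, and defines a monoidal category $\C_i$.

If $\mu_i=0$, then $V_\lambda\odot V_\mu\cong V_{\lambda+\mu}$. In that case $\sigma_{\lambda,\mu}$ and $\sigma_{\mu,\lambda}$ are isomorphisms in $\C_i$, and the product with $V_\mu$ is a fully faithful functor.

\subsection{Four lines}\label{ss:lines}

For $\lambda,\mu,\kappa\in R$, the space
\[D(\lambda,\mu,\kappa)=\Hom(V_{\lambda+\mu+\kappa-\alpha},V_\lambda\ten V_\mu\ten V_\kappa)\]
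has dimension two. The projections onto $V_{\lambda+\mu-\alpha}\subset V_\lambda\ten V_\mu$ and $V_{\mu+\kappa-\alpha}\subset V_\mu\ten V_\kappa$ act on it as idempotents $p_1,p_2$ of rank one.

\begin{proposition}\hfill
\begin{enumerate}
\item Up to isomorphism, $(D(\lambda,\mu,\kappa),p_1,p_2)$ only depends on $\lambda_i,\mu_i,\kappa_i$.
\item If $w_i\neq0$, the lines $\im p_1$, $\Ker p_1$, $\im p_2$ and $\Ker p_2$ are distinct.
\end{enumerate}
\end{proposition}

\begin{pf}
(1) Set $\lambda^0=\lambda-\lambda_i\vp$, and similarly for $\mu,\kappa$. In $\C_i$, the triple product is
\[(V_{\lambda^0}\odot V_{\lambda_i\vp})\odot(V_{\mu^0}\odot V_{\mu_i\vp})\odot(V_{\kappa_i\vp}\odot V_{\kappa^0}).\]
Use $\sigma$ to move $V_{\mu^0}$ to the left of $V_{\lambda_i\vp}$. This respects $p_1$, being an isomorphism on $V_\lambda\odot V_\mu$. It respects $p_2$, which only involves $V_{\mu_i\vp}\odot V_\kappa$. The factors $V_{\lambda^0},V_{\mu^0},V_{\kappa^0}$ are now on the outside, and can be dropped.

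(2) The space $D_N=\Hom(V_{N\vp-\alpha},V_\vp^{\ten N})$ has dimension $N-1$. The projection $p$ in positions $k,k+1$ acts on it as a rank one idempotent $z_k\ten z^k$, with $z_k\in D_N$ and $z^k\in D_N^*$. Consider the matrix $G_N=(z^k(z_l))$. It has $1$'s on the diagonal, and $z^k(z_{k+1})z^{k+1}(z_k)=w_i$. It is tridiagonal, because two disjoint projections lower the highest weight by $2\alpha$. Consequently,
\begin{equation}\label{eq:last}
\text{if $z=\textstyle\sum_{k\leq l}c_kz_k$ with $c_l\neq0$, then $z^{l+1}(z)\neq0$.}
\end{equation}
For $l=N-1$, this is read in $D_{N+1}$, which contains $D_N$. Thus the $z_k$ are linearly independent. So are the $z^k$, by the same argument in the opposite category. Hence $G_N$ is invertible for every $N$.

It follows that a block of consecutive factors fuses to its Cartan component precisely on the common kernel of the $z^k$ interior to that block. The complementary summand of $D_N$ is spanned by the corresponding $z_k$. Set $a=\lambda_i$, $b=a+\mu_i$ and $N=b+\kappa_i$. By (1), $D(\lambda,\mu,\kappa)=\bigcap_{k\neq a,b}\Ker z^k$, and in this space
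\[\Ker p_1=\Ker z^a,\quad\Ker p_2=\Ker z^b,\quad\im p_1\subset\langle z_k\rangle_{k<b},\quad\im p_2\subset\langle z_k\rangle_{k>a}.\]
The two kernels are distinct. A vector in both images lies in $\langle z_k\rangle_{a<k<b}$ and is killed by the corresponding $z^k$, so it is zero. A vector in $\im p_1\cap\Ker p_2$ is killed by all $z^k$ with $k\neq a$. By \eqref{eq:last} it lies in $\langle z_k\rangle_{k<a}$, and is zero since $G_a$ is invertible. The case of $\im p_2\cap\Ker p_1$ is symmetric.
\end{pf}

\subsection{Associativity of Cartan components}\label{ss:assoc}

The equation $m\circ(m\ten1)=\omega(\lambda,\mu,\kappa)\,m\circ(1\ten m)$ defines a $3$--cocycle $\omega$ on $P_+$. Since $P_+\cong\IN^I\times\IZ^b$ has the homology of a torus, the class of $\omega$ is determined by its alternation $\Omega\in\Hom(\Lambda^3P,\IC^\times)$. Explicitly, $\Omega(\lambda,\mu,\kappa)$ is the ratio of the two sides of the Yang--Baxter equation for the maps $\sigma$ on $V_\lambda\ten V_\mu\ten V_\kappa$. This ratio is unchanged if these maps are rescaled.

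\begin{proposition}
If $\C$ is non--degenerate, there is a twist of $\C$ in which the morphisms $m_{\lambda,\mu}$ can be chosen to be associative.
\end{proposition}

\begin{pf}
We first show that $\Omega(\alpha,-,-)=1$. Work in $\C_i$, where $V_\vp\odot V_\vp=V_{2\vp}\oplus V_\delta$, with $\delta=2\vp-\alpha$ and $\delta_i=0$. Let $\lambda,\mu\in P_+$ satisfy $\lambda_i=\mu_i=0$. Iterating $\sigma_{\mu,\vp}$ moves $V_\mu$ across any power of $V_\vp$. The move across $V_\vp\odot V_\vp$ preserves both summands, and restricts on $V_\delta$ to a multiple of $\sigma_{\mu,\delta}$.

The Yang--Baxter equation for $V_\lambda,V_\mu$ and $V_\vp\odot V_\vp$ holds up to $\Omega(\lambda,\mu,\vp)^2$. Restricting to $V_\delta$ gives $\Omega(\lambda,\mu,\delta)=\Omega(\lambda,\mu,\vp)^2$, that is $\Omega(\lambda,\mu,\alpha)=1$.

Next, the composition $V_\delta\odot V_\vp\to V_\vp^{\odot3}\to V_\vp\odot V_\delta$ of the inclusion and the projection is non--zero, since $w_i\neq0$. It is therefore a multiple of $\sigma_{\delta,\vp}$. By construction it commutes with the moves of $V_\mu$. Hence $\Omega(\mu,\delta,\vp)=1$, that is $\Omega(\mu,\alpha,\vp)=1$. The claim follows, since $\vp$ and the $\mu$ above generate $P$.

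As $i$ is arbitrary, $\Omega$ descends to $P/Q$. An alternating trilinear form on a finitely generated abelian group is the alternation of a trilinear form, and the latter is a $3$--cocycle. Twisting by it, or by its inverse, makes $\omega$ a coboundary. We may then rescale $m$.
\end{pf}

From now until the end of Section \ref{s:tensor}, we assume that $\C$ is non--degenerate, that $m$ is associative, and that $m_{0,\lambda}=m_{\lambda,0}=1$. Then $\iota$ is coassociative.

\subsection{Simple root components}\label{ss:ef}

\begin{lemma}
There are non--zero morphisms
\[f_{\lambda,\mu}:V_{\lambda+\mu-\alpha}\to V_\lambda\ten V_\mu,\qquad e_{\lambda,\mu}:V_\lambda\ten V_\mu\to V_{\lambda+\mu-\alpha}\qquad(\lambda,\mu\in R)\]
such that, for any $\kappa\in P_+$,
\begin{align}
(1\ten m)(f_{\lambda,\mu}\ten1)\iota&=f_{\lambda,\mu+\kappa}=(1\ten m)(\iota_{\lambda,\kappa}\ten1)f_{\lambda+\kappa,\mu},\label{eq:f}\\
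m(e_{\lambda,\mu}\ten1)(1\ten\iota)&=e_{\lambda,\mu+\kappa}=e_{\lambda+\kappa,\mu}(m_{\lambda,\kappa}\ten1)(1\ten\iota).\label{eq:e}
\end{align}
\end{lemma}

\begin{pf}
Let $\Lambda(\lambda,\mu)$ be the line $\Hom(V_{\lambda+\mu-\alpha},V_\lambda\ten V_\mu)$. The two sides of \eqref{eq:f} define linear maps
\[\Lambda(\lambda,\mu)\longrightarrow\Lambda(\lambda,\mu+\kappa)\longleftarrow\Lambda(\lambda+\kappa,\mu).\]
By (co)associativity, maps of the same kind compose, and maps of different kinds commute. If $\kappa\in R$, they are non--zero by Proposition \ref{ss:lines}. Indeed, $1\ten m$ has kernel $\im p_2$, and is applied to $\im p_1$ and to $\Ker p_1$ respectively. By composition, they are non--zero for all $\kappa$.

The maps of the first kind identify the $\Lambda(\lambda,\mu)$, $\mu\in R$, with a single line $\Lambda(\lambda)$. Those of the second kind form an inverse system of isomorphisms between the $\Lambda(\lambda)$, indexed by a directed set. A non--zero element of its limit gives the $f_{\lambda,\mu}$. The $e_{\lambda,\mu}$ are obtained in the same way in the opposite category.
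\end{pf}

We write $e^i,f^i$ and $R_i$ when $i$ needs to be specified.

\section{The fiber functor}\label{s:fiber}

In this section, we construct a functor from $\C$ to $P$--graded vector spaces, and show that it gives each object its classical character.

\subsection{Stable multiplicity spaces}

For $X\in\C$, $\lambda\in P_+$ and $\nu\in P$, set
\[S_\lambda(X)_\nu=\Hom(V_{\lambda+\nu},X\ten V_\lambda).\]
For $\kappa\in P_+$, define $t_\kappa:S_\lambda(X)_\nu\to S_{\lambda+\kappa}(X)_\nu$ by
\[t_\kappa\varphi=(1\ten m_{\lambda,\kappa})(\varphi\ten1)\,\iota_{\lambda+\nu,\kappa}.\]
Since $t_\kappa t_{\kappa'}=t_{\kappa+\kappa'}$, we may set
\[\F(X)_\nu=\varinjlim_\lambda S_\lambda(X)_\nu,\qquad\F(X)=\bigoplus_\nu\F(X)_\nu.\]
We denote the class of $\varphi$ by $[\varphi]$. The functor $\F$ commutes with direct sums, and $\ch\F(X)\leq\ch X$ coefficientwise by \eqref{eq:PRV}. The space $\F(V_\eta)_\eta$ is spanned by the non--zero vector $v_\eta=[\iota_{\eta,\lambda}]$.

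\subsection{The filtration on a tensor product}\label{ss:filtration}

Decomposing $Y\ten V_\lambda$ into simple objects gives an isomorphism
\[\Gamma:\bigoplus_{\nu'+\nu''=\nu}S_{\lambda+\nu''}(X)_{\nu'}\ten S_\lambda(Y)_{\nu''}\longrightarrow S_\lambda(X\ten Y)_\nu,\qquad\varphi\ten\psi\mapsto(1\ten\psi)\varphi.\]
Only finitely many $\nu''$ occur, independently of $\lambda$. Give the corresponding summand the degree $\hgt(\nu'')$, and consider the associated increasing filtration.

For a morphism $e:V_\lambda\ten V_\kappa\to V_{\lambda+\kappa-\beta}$, set $T_e\varphi=(1\ten e)(\varphi\ten1)\iota$. Thus $T_m=t_\kappa$.

\begin{lemma}
$T_e\,\Gamma(\varphi\ten\psi)=\Gamma(t_\kappa\varphi\ten T_e\psi)$ modulo terms of degree less than $\hgt(\nu''+\beta)$.
\end{lemma}

\begin{pf}
The left--hand side is $(1\ten\widetilde\psi)(\varphi\ten1)\iota$, where
\[\widetilde\psi=(1\ten e)(\psi\ten1):V_{\lambda+\nu''}\ten V_\kappa\to Y\ten V_{\lambda+\kappa-\beta}.\]
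Decompose the source of $\widetilde\psi$. Its Cartan component contributes $\Gamma(t_\kappa\varphi\ten T_e\psi)$. The other constituents have lower highest weights, and contribute in lower degree.
\end{pf}

In particular, the maps $t_\kappa$ are filtered. Since direct limits are exact, $\F(X\ten Y)$ has a filtration, finite in each weight, such that
\begin{equation}\label{eq:gr}
\operatorname{gr}\F(X\ten Y)=\F(X)\ten\F(Y).
\end{equation}

\subsection{Characters}\label{ss:char}

\begin{theorem}
$\ch\F(X)=\ch X$ for any $X\in\C$.
\end{theorem}

\begin{pf}
For $\beta\in Q_+$, set
\[\epsilon_\beta(\lambda)=\dim L(\lambda)_{\lambda-\beta}-\dim\F(V_\lambda)_{\lambda-\beta}\geq0.\]
We have $\epsilon_0=0$. Assume that $\epsilon_\gamma=0$ whenever $\hgt(\gamma)<\hgt(\beta)$, and consider the coefficient of $e^{\lambda+\mu-\beta}$ in $\ch X-\ch\F(X)$ for $X=V_\lambda\ten V_\mu$. By \eqref{eq:gr}, it is equal to $\epsilon_\beta(\lambda)+\epsilon_\beta(\mu)$. Decomposing $X$ shows that it is also equal to $\epsilon_\beta(\lambda+\mu)$, since only the Cartan component can contribute.

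Thus $\epsilon_\beta(n\lambda)=n\epsilon_\beta(\lambda)$ for all $n$. On the other hand, $\epsilon_\beta$ is bounded by the value at $\beta$ of Kostant's partition function. It is therefore zero.
\end{pf}

\section{Chevalley generators}\label{s:gen}

In this section, we prove the following.

\subsection{}\label{ss:gen}

\begin{theorem}
There are a quantum datum $K$ and natural operators $E_i,F_i$ on $\F$ which make each $\F(X)$ a $K$--module. Moreover, $\F(V_\lambda)\cong L_K(\lambda)$, so that $\F:\C\to\O_K$ is an equivalence of linear categories.
\end{theorem}

The proof occupies \S\ref{ss:EF}--\S\ref{ss:rank2}.

\subsection{The operators $E_i$ and $F_i$}\label{ss:EF}

For $\varphi\in S_\lambda(X)_\nu$ and $\mu\in R_i$, set
\begin{align*}
E_i^\mu\varphi&=(1\ten e^i_{\lambda,\mu})(\varphi\ten1)\,\iota_{\lambda+\nu,\mu}\in S_{\lambda+\mu-\alpha_i}(X)_{\nu+\alpha_i}&&\text{if }\lambda\in R_i,\\
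F_i^\mu\varphi&=(1\ten m_{\lambda,\mu})(\varphi\ten1)\,f^i_{\lambda+\nu,\mu}\in S_{\lambda+\mu}(X)_{\nu-\alpha_i}&&\text{if }\lambda+\nu\in R_i.
\end{align*}
By \eqref{eq:f}--\eqref{eq:e} and (co)associativity,
\[t_\kappa E_i^\mu=E_i^{\mu+\kappa}=E_i^\mu t_\kappa\qquad\text{and}\qquad t_\kappa F_i^\mu=F_i^{\mu+\kappa}=F_i^\mu t_\kappa.\]
These maps therefore induce natural operators $E_i,F_i$ on $\F$, which do not depend on $\mu$.

If $\eta\in R_i$, then $F_iv_\eta=[f^i_{\eta,\lambda}]$ by \eqref{eq:f}. The vector $E_i[f^i_{\eta,\lambda}]$ is the class of $(1\ten e^i)(f^i\ten1)\iota$. This is a non--zero multiple of a Cartan embedding, because $\im p_1\neq\Ker p_2$. Thus,
\begin{equation}\label{eq:nonzero}
E_iF_iv_\eta\neq0\quad\text{if }\eta_i>0.
\end{equation}

\subsection{Commutators}\label{ss:comm}

\begin{lemma}
If $i\neq j$, then $[E_i,F_j]=0$. For each $i$, there are maps $u:R_i\to(\IC^2)^*$ and $u':R_i\to\IC^2$ such that
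\[[E_i,F_i][\varphi]=\langle u(\lambda),u'(\lambda+\nu)\rangle\,[\varphi]\]
for any $X$, any $\lambda,\lambda+\nu\in R_i$ and any $\varphi\in S_\lambda(X)_\nu$.
\end{lemma}

\begin{pf}
Fix $\mu,\kappa\in R_i\cap R_j$, and let $\lambda\in R_i$, $\lambda+\nu\in R_j$. Both $E_i^\kappa F_j^\mu\varphi$ and $F_j^\kappa E_i^\mu\varphi$ have the form $(1\ten B)(\varphi\ten1\ten1)A$, with
\[A:V_{\lambda+\nu+\mu+\kappa-\alpha_j}\to V_{\lambda+\nu}\ten V_\mu\ten V_\kappa,\qquad B:V_\lambda\ten V_\mu\ten V_\kappa\to V_{\lambda+\mu+\kappa-\alpha_i}.\]
In the first case, $A=(f^j\ten1)\iota$ and $B=e^i(m\ten1)$. In the second, $A=(\iota\ten1)f^j$ and $B=m(e^i\ten1)$.

Decompose $V_\mu\ten V_\kappa$. The morphism $A$ only involves the summands $V_{\mu+\kappa}$ and $V_{\mu+\kappa-\alpha_j}$, and $B$ only involves $V_{\mu+\kappa}$ and $V_{\mu+\kappa-\alpha_i}$. By \eqref{eq:f}--\eqref{eq:e}, the summand $V_{\mu+\kappa}$ contributes
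\[(1\ten e^i_{\lambda,\mu+\kappa})(\varphi\ten1)f^j_{\lambda+\nu,\mu+\kappa}\]
in both cases. These contributions cancel in the commutator, and there are no others if $i\neq j$.

If $i=j$, there remains the summand $V_{\mu+\kappa-\alpha_i}$. The corresponding component of $A$ is a multiple of $\iota$, by a scalar which only depends on $\lambda+\nu$. That of $B$ is a multiple of $m$, by a scalar which only depends on $\lambda$. Each of the two terms of the commutator therefore contributes $t_{\mu+\kappa-\alpha_i}\varphi$, multiplied by a function of $\lambda$ and by a function of $\lambda+\nu$.
\end{pf}

\subsection{Relations in rank one}\label{ss:rank1rel}

\begin{proposition}
After rescaling $F_i$ by a constant, $[E_i,F_i]$ acts on $\F(X)_\nu$ by
\[k_i(\nu)=K_i'(\nu)(\nu_i)_{s_i},\]
where $s_i$ is equal to $1$ or is not a root of unity, and $K_i'$ is a character of $P$ with $K_i'(\alpha_i)=s_i^{-1}$.
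\end{proposition}

\begin{pf}
We drop the index $i$. For $\nu\in P_+$, define $k(\nu)$ by $[E,F]v_\nu=k(\nu)v_\nu$. Then $k(\nu)=0$ if $\nu_i=0$, since $\F(V_\nu)_{\nu-\alpha}=0$. Otherwise $k(\nu)\neq0$, by \eqref{eq:nonzero}. Since $v_\nu$ is represented in every $S_\lambda(V_\nu)_\nu$, Lemma \ref{ss:comm} gives
\begin{equation}\label{eq:hankel}
\langle u(\lambda),u'(\lambda+\nu)\rangle=k(\nu)\qquad(\lambda\in R,\ \nu\in P_+).
\end{equation}
The matrix of pairings of $u(\lambda),u(\lambda+\vp)$ with $u'(\lambda+\vp),u'(\lambda+2\vp)$ is triangular, with diagonal entries $k(\vp)\neq0$. Both pairs are therefore bases.

Fix $\lambda_0\in R$, and set $\lambda_1=\lambda_0+\vp$. For $\mu\in P_+$, define $g_\mu\in GL_2(\IC)$ by
\[u(\lambda_0+\mu)g_\mu=u(\lambda_0),\qquad u(\lambda_1+\mu)g_\mu=u(\lambda_1).\]
By \eqref{eq:hankel}, $u'(\lambda'+\mu)=g_\mu u'(\lambda')$ for all $\lambda'\in\lambda_1+P_+$. These vectors span $\IC^2$, so $g$ is multiplicative, and extends to a homomorphism $P\to GL_2(\IC)$. Pairing with $u'(\lambda')$, $\lambda'\gg0$, shows that $u(\lambda+\mu)g_\mu=u(\lambda)$ for all $\lambda\in R$. Consequently,
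\[\langle u(\lambda),u'(\lambda')\rangle=\langle u_1,g_{\lambda'-\lambda}u_1'\rangle\qquad(\lambda\in R,\ \lambda'\in\lambda_1+P_+),\]
where $u_1=u(\lambda_1)$ and $u_1'=u'(\lambda_1)$. Thus $[E,F]$ acts on $\F(X)_\nu$ by $k(\nu):=\langle u_1,g_\nu u_1'\rangle$, for every $\nu\in P$.

If $\mu\in P_+$ and $\mu_i=0$, then $k(\mu)=k(0)=0$, so $u_1'$ is an eigenvector of $g_\mu$. So is $g_\vp u_1'$, with the same eigenvalue, and therefore $g_\mu$ is a scalar. Let $y$ and $sy$ be the eigenvalues of $g_\vp$. Since $k(0)=0$, the Cayley--Hamilton theorem gives $k(n\vp)=k(\vp)y^{n-1}(n)_s$ for $n\in\IZ$. Hence $k$ is a non--zero multiple of $K'(\nu)(\nu_i)_s$, where $K'(\vp)=y$ and $K'(\mu)=g_\mu$ for $\mu$ as above.

We have $(n)_s\neq0$ for $n>0$, so $s$ is not a non--trivial root of unity. Finally, the $\alpha$--string through $v_\vp$ has two elements. The trace of $[E,F]$ on it vanishes, so $k(\vp-\alpha)=-k(\vp)$. This reads $K'(\alpha)=s^{-1}$.
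\end{pf}

Set $K_i(\nu)=s_i^{\nu_i}K_i'(\nu)$, so that $K_i(\alpha_i)=s_i$. Exchanging the two eigenvalues of $g_{\vp_i}$ inverts $s_i$, exchanges $K_i$ and $K_i'$, and multiplies $k_i$ by a constant. Choose a homomorphism $\val:\IC^\times\to\IQ$ which does not vanish on any $s_i\neq1$. We order the eigenvalues so that $\val(s_i)>0$ whenever $s_i\neq1$.

\subsection{Relations in rank two}\label{ss:rank2}

\begin{proposition}
The characters $K_i,K_i'$ form a quantum datum.
\end{proposition}

\begin{pf}
We must prove (Q1) for $i\neq j$, and (Q3). A direct summation gives
\begin{equation}\label{eq:sum}
\sum_{a=0}^{l-1}k_i(\gamma-a\alpha_i)=K_i'(\gamma)\,(l)_{s_i}(\gamma_i-l+1)_{s_i}.
\end{equation}
If $x\neq0$ has weight $\gamma$ and $E_ix=0$, then $E_iF_i^lx$ is $F_i^{l-1}x$ multiplied by \eqref{eq:sum}. Since $F_i$ is locally nilpotent on $\F(V_\lambda)$, any such $x\in\F(V_\lambda)$ satisfies $\gamma_i\geq0$ and $F_i^{\gamma_i}x\neq0$.

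Set $n=1-a_{ij}$ and $\gamma^a=-\alpha_j-a\alpha_i$. Define operators $y_a$ of degree $\gamma^a$ by
\[y_0=F_j,\qquad y_{a+1}=F_iy_a-K_i'(\gamma^a)\,y_aF_i.\]
Using $k_i(\nu+\gamma)-K_i'(\gamma)k_i(\nu)=k_i(\gamma)K_i(\nu)$, one finds by induction that
\[[E_i,y_a]=\big(k_i(\gamma^0)+\cdots+k_i(\gamma^{a-1})\big)\,y_{a-1}K_i.\]
By \eqref{eq:sum}, $[E_i,y_n]=0$. Let $\lambda\in P_+$ satisfy $\lambda_i=n$. The vector $y_nv_\lambda$ is killed by $E_i$, and its weight $\gamma$ has $\gamma_i=-1$. It is therefore zero.

We have $y_n=\sum_lb_lF_i^{n-l}F_jF_i^l$, where
\[b(z)=\sum_lb_lz^l=\prod_{a=0}^{n-1}\big(1-s_i^aK_i'(\alpha_j)^{-1}z\big).\]
Applying $E_j$ to $y_nv_\lambda=0$, and using $F_i^nv_\lambda\neq0$, gives $\sum_lb_l\,k_j(\lambda-l\alpha_i)=0$. Equivalently,
\[\sum_lb_l\,K_j'(\alpha_i)^{-l}\,(\lambda_j-la_{ji})_{s_j}=0\]
for every $\lambda_j\geq0$. Subtracting two consecutive equations shows that $b(K_j(\alpha_i)^{-1})=0$. It follows that $b(K_j'(\alpha_i)^{-1})=0$ too, trivially so if $s_j=1$. Hence there are integers $0\leq a,a'\leq|a_{ij}|$ such that
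\[K_j(\alpha_i)K_i'(\alpha_j)=s_i^a\qquad\text{and}\qquad K_j'(\alpha_i)K_i'(\alpha_j)=s_i^{a'}.\]
Taking the ratio and applying $\val$ yields
\[|a_{ji}|\val(s_j)=(a'-a)\val(s_i)\leq|a_{ij}|\val(s_i).\]
Exchanging $i$ and $j$ shows that equality holds. This gives (Q3), since the Dynkin diagram is connected. It also shows that $s_i=1$ or $a=0$, which is (Q1).
\end{pf}

Thus $\F(V_\lambda)$ is a $K$--module with a singular vector of weight $\lambda$, and has $L_K(\lambda)$ as a subquotient. By Theorems \ref{ss:char} and \ref{ss:reps}, the two have the same character, and are therefore isomorphic. This proves Theorem \ref{ss:gen}.

\section{The tensor structure}\label{s:tensor}

Let $K$ be any quantum datum for which the operators $E_i,F_i$ satisfy \eqref{eq:chev}. We show in this section that $\F:\C\to\O_K$ is a tensor functor.

\subsection{Two natural maps}\label{ss:maps}

For $\kappa,\eta\in P_+$, define
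\begin{align*}
\pi_\kappa&:\F(X\ten V_\kappa)\to\F(X),&[\varphi]&\mapsto[(1\ten m)\varphi],\\
\ell_\eta&:\F(Y)\to\F(V_\eta\ten Y),&[\psi]&\mapsto[(1\ten\psi)\iota].
\end{align*}
By (co)associativity these are well--defined, $\pi_\kappa$ commutes with the $F_i$, and $\ell_\eta$ commutes with the $E_i$. Moreover, $\pi_\kappa\ell_\eta=\ell_\eta\pi_\kappa$. Under \eqref{eq:gr}, $\pi_\kappa$ is the projection onto the top graded piece $\F(X)\ten v_\kappa$.

\begin{lemma}
The map $\pi_\kappa$ is injective on singular vectors. If two maps into $\F(X\ten V_\kappa)$ commute with the $E_i$, and agree after composition with $\pi_\kappa$, they are equal.
\end{lemma}

\begin{pf}
By Lemma \ref{ss:filtration}, $E_i$ raises the filtration by at most one, and induces $1\ten E_i$ on \eqref{eq:gr}. The leading term of a non--zero singular vector is therefore killed by all $1\ten E_i$. Since $\F(V_\kappa)$ is irreducible, it lies in $\F(X)\ten v_\kappa$. The second statement follows, since any non--zero subspace stable under the $E_i$ contains a non--zero singular vector.
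\end{pf}

\subsection{Construction of $J$}\label{ss:J}

\begin{proposition}
There is a tensor structure $J_{X,Y}:\F(X)\ten\F(Y)\to\F(X\ten Y)$ on $\F:\C\to\O_K$ such that
\begin{equation}\label{eq:J}
\pi_\kappa\circ J_{X,V_\kappa}=1\ten v_\kappa^*\qquad\text{and}\qquad J_{V_\eta,Y}(v_\eta\ten y)=\ell_\eta(y).
\end{equation}
\end{proposition}

\begin{pf}
The modules $\F(X\ten V_\kappa)$ and $\F(X)\ten\F(V_\kappa)$ lie in $\O_K$ and have the same character. Their spaces of singular vectors of a given weight $\eta$ thus have the same dimension. Such vectors are killed by the $F_i^{\eta_i+1}$. Hence $\pi_\kappa$ embeds the first of these spaces into
\[\{x\in\F(X)_{\eta-\kappa}\,|\,F_i^{\eta_i+1}x=0\text{ for all }i\}.\]
By Theorem \ref{ss:reps} (3), $1\ten v_\kappa^*$ identifies the second with all of it.

There is therefore an isomorphism of modules $J_{X,V_\kappa}$ for which the first identity in \eqref{eq:J} holds on singular vectors. It then holds everywhere, because both sides commute with the $F_i$. By Lemma \ref{ss:maps}, $J_{X,V_\kappa}$ is unique, and hence natural in $X$. Extend it additively to all $Y$. It is clearly compatible with the unit.

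It suffices to check the second identity for $Y=V_\kappa$. Both of its sides commute with the action of $E_i$ on $y$, and $\pi_\kappa$ maps both to $v_\kappa^*(y)v_\eta$. They are equal by Lemma \ref{ss:maps}.

It remains to prove that
\[J_{X\ten Y,Z}\circ(J_{X,Y}\ten1)=J_{X,Y\ten Z}\circ(1\ten J_{Y,Z})\]
for $X=V_\eta$ and $Z=V_\kappa$. The subspace $v_\eta\ten\F(Y)\ten\F(Z)$ generates the source under the $F_i$. On $v_\eta\ten y\ten z$, the two sides are equal to
\[J_{X\ten Y,Z}(\ell_\eta y\ten z)\qquad\text{and}\qquad\ell_\eta J_{Y,Z}(y\ten z).\]
Both expressions commute with the action of $E_i$ on $y\ten z$, and $\pi_\kappa$ maps both to $v_\kappa^*(z)\ell_\eta y$. They agree, again by Lemma \ref{ss:maps}.
\end{pf}

\subsection{Proof of Theorem \ref{ss:main}}

By Proposition \ref{ss:assoc}, Theorem \ref{ss:gen} and Proposition \ref{ss:J}, a twist of $\C$ is tensor equivalent to $\O_K$. This proves (1). In finite type, $s_i=q^{2d_i}$ for some $q$, and we take $q=1$ if all $s_i=1$. Part (2) then follows from Lemma \ref{ss:twist}. \qed

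\section{Braided categories}\label{s:br}

In this section, $\C$ is a category of type $\g$ with a braiding $c$. We prove Theorem \ref{ss:braided}.

\subsection{Non--degeneracy}

On $D(\vp_i,\vp_i,\vp_i)$, the operator $c_1=c\ten1$ is a linear combination of $1$ and $p_1$, and $c_2=1\ten c$ is one of $1$ and $p_2$. The naturality of the braiding gives $c_1c_2\,p_1=p_2\,c_1c_2$.

If $w_i=\tr(p_1p_2)=0$, then $p_1p_2=0$ or $p_2p_1=0$. Some non--zero vector is then fixed by one of the idempotents and killed by the other. This vector is an eigenvector of $c_1c_2$, so $p_1$ and $p_2$ have the same eigenvalue on it. This is a contradiction, and $\C$ is non--degenerate.

\subsection{The bicharacter $r$}\label{ss:r}

Since $c$ satisfies the Yang--Baxter equation, the form $\Omega$ of \S\ref{ss:assoc} is trivial. We may therefore choose $m$ to be associative without twisting. Define $r$ by
\[m_{\mu,\lambda}\circ c=r(\lambda,\mu)\,m_{\lambda,\mu}.\]
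By the hexagon axioms, $r$ is bimultiplicative. It extends to a bicharacter on $P$, and $\theta_\C(\lambda)=r(\lambda,\lambda)$. Multiplying $m$ by a bicharacter changes $r$ by an alternating bicharacter, and any such change can be achieved. Thus $r$ can be made equal to any given bicharacter with diagonal $\theta_\C$.

\begin{lemma}
The following holds on $\F(X)_\nu$:
\[\pi_\kappa\circ\F(c_{V_\kappa,X})\circ\ell_\kappa=r(\kappa,\nu)\qquad\text{and}\qquad\pi_\kappa\circ\F(c_{X,V_\kappa}^{-1})\circ\ell_\kappa=r(\nu,\kappa)^{-1}.\]
\end{lemma}

\begin{pf}
For $\varphi\in S_\lambda(X)_\nu$, the hexagon axiom and naturality give
\begin{align*}
(1\ten m_{\kappa,\lambda})(c_{V_\kappa,X}\ten1)(1\ten\varphi)\iota
&=r(\kappa,\lambda)^{-1}(1\ten m_{\lambda,\kappa})\,c_{V_\kappa,X\ten V_\lambda}(1\ten\varphi)\iota\\
&=r(\kappa,\lambda)^{-1}(1\ten m_{\lambda,\kappa})(\varphi\ten1)\,c_{V_\kappa,V_{\lambda+\nu}}\,\iota\\
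&=r(\kappa,\nu)\,t_\kappa\varphi.
\end{align*}
The second identity is the first one for the reverse braiding.
\end{pf}

\subsection{The quantum datum}\label{ss:Kr}

\begin{proposition}
For each $i$, $\{r(\alpha_i,-)^{-1},r(-,\alpha_i)\}=\{K_i,K_i'\}$.
\end{proposition}

\begin{pf}
Take $X=V_{2\vp_i}$, so that $E_i^2\neq0$ on $\F(X)$. Lemma \ref{ss:r} provides two maps $\F(X)\to\F(X)\ten\F(V_\kappa)$ which commute with the $E_i$. On $\F(X)_\nu$, each of them has the form
\[x\longmapsto\chi(\nu)\,x\ten v_\kappa+g(x)\ten F_iv_\kappa+\cdots,\]
where $\chi=r(\kappa,-)$ or $\chi=r(-,\kappa)^{-1}$, and the omitted terms involve other weights of $\F(V_\kappa)$. Set $z=\chi(\alpha_i)$. Commuting with $E_i$ and comparing the coefficients of $v_\kappa$ gives
\[k_i(\kappa)\,g(x)=\chi(\nu)\big(z-K_i(\kappa)\big)E_ix.\]
If $\kappa_i=0$, it follows that $z=K_i(\kappa)=K_i'(\kappa)$. If $\kappa=\vp_i$, then $F_i^2v_\kappa=0$, and the coefficients of $F_iv_\kappa$ give $K_i'(\kappa)E_ig(x)=g(E_ix)$. Combining the two equations yields $(z-K_i(\kappa))(z-K_i'(\kappa))=0$.

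Each of $r(\alpha_i,-)^{-1}$ and $r(-,\alpha_i)$ is therefore equal to $K_i$ or to $K_i'$. These two characters take mutually inverse values on $\alpha_i$. If they coincide, then $s_i^2=1$, so that $s_i=1$ and $K_i=K_i'$.
\end{pf}

\subsection{Proof of Theorem \ref{ss:braided}}

By Proposition \ref{ss:Kr}, $\theta_\C$ is admissible, and the characters $r(\alpha_i,-)^{-1}$, $r(-,\alpha_i)$ form a quantum datum. After rescaling the $F_i$ by constants, \eqref{eq:chev} holds for this datum. We denote it by $K$ from now on, and let $J$ be the corresponding tensor structure of Proposition \ref{ss:J}.

Since $K_i(\kappa)=r(\alpha_i,\kappa)^{-1}$, the map $x\mapsto r(\operatorname{wt}x,\kappa)^{-1}J(x\ten v_\kappa)$ commutes with the $E_i$. By Lemmas \ref{ss:maps} and \ref{ss:r}, it is equal to $\F(c_{X,V_\kappa}^{-1})\circ\ell_\kappa$. In view of \eqref{eq:J}, this says that the braiding transported to $\O_K$ satisfies \eqref{eq:R}.

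The subspace $\F(X)\ten v_\kappa$ generates $\F(X)\ten\F(V_\kappa)$, so \eqref{eq:R} determines the braiding. Hence $\C$ is braided equivalent to the category of Theorem \ref{ss:reps} (4) attached to $r$. By \S\ref{ss:r}, two categories with the same $\theta$ are equivalent.

Conversely, let $\theta$ be admissible, and $r$ a bicharacter with diagonal $\theta$. Then $r$ defines a quantum datum, and the corresponding braided category has invariant $\theta$ by \eqref{eq:R}. \qed

\section{Unitary categories}\label{s:un}

In this section, $\g$ is finite--dimensional and $\C$ is a rigid $C^*$--tensor category of type $\g$. We prove Theorem \ref{ss:unitary}. Let $d$ be the intrinsic dimension of $\C$, and $\tr$ its normalised trace \cite[Ch. 2]{NT2}. Set $d(\lambda)=d(V_\lambda)$. We choose $\iota$ to be isometric and $m=\iota^*$; no associativity is required here.

\subsection{A monotone coupling}\label{ss:coupling}

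Fix $X\in\C$, and let $\Pi^\lambda_\nu$ be the projection of $X\ten V_\lambda$ onto its $V_{\lambda+\nu}$--isotypic component. The numbers
\[\mathsf p_\lambda(\nu)=\tr\Pi^\lambda_\nu=\dim S_\lambda(X)_\nu\,\frac{d(\lambda+\nu)}{d(X)d(\lambda)}\]
form a probability measure on the weights of $X$. For $\kappa\in P_+$, set
\[\mathsf q(\nu',\nu)=\tr\big(\Pi^{\lambda+\kappa}_\nu(1\ten m_{\lambda,\kappa})(\Pi^\lambda_{\nu'}\ten1)(1\ten\iota_{\lambda,\kappa})\big)\geq0.\]
Summing over $\nu'$ gives $\mathsf p_{\lambda+\kappa}(\nu)$. Summing over $\nu$ gives $\mathsf p_\lambda(\nu')$, since the partial trace of $\iota m$ over $V_\kappa$ is a scalar. Moreover, $\mathsf q(\nu',\nu)=0$ unless $V_{\lambda+\kappa+\nu}$ occurs in $V_{\lambda+\nu'}\ten V_\kappa$, which requires $\nu'-\nu\in Q_+$.

It follows that $\mathsf p_\lambda(\nu+Q_+)$ and $\mathsf p_\lambda((\nu+Q_+)\setminus\{\nu\})$ decrease as $\lambda$ increases. Hence $d(\lambda+\nu)/d(\lambda)$ converges as $\lambda\to\infty$. The limit is at least $1/d(X)$ by Frobenius reciprocity, and is multiplicative in $\nu$. It is therefore equal to $e^{\langle\nu,\xi\rangle}$ for a real $\xi$, and $d(X)=\ch X(e^\xi)$ for all $X$. Characters being $W$--invariant, we may replace $\xi$ by a dominant conjugate in this last formula.

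\subsection{Asymptotics along a wall}\label{ss:wall}

Fix $i$, and let $\hgt_i:P\to\IQ$ be the additive map with $\hgt_i(\alpha_j)=1-\delta_{ij}$. Set $\lambda=n\rho'$, where $\rho'=\sum_{j\neq i}\vp_j$.

\begin{lemma}
The means of $\hgt_i$ with respect to $\mathsf p_\lambda$ and to $\mathsf p_{\lambda+\vp_i}$ have the same limit as $n\to\infty$.
\end{lemma}

\begin{pf}
Let $W_\xi$ be the stabiliser of $\xi$, and $\Theta$ the product of its positive coroots. By Weyl's formula, $d(\lambda+\eta)$ is a constant multiple of
\[\sum_{w\in W_\xi\backslash W}\varepsilon(w)\,\Theta(w(\lambda+\eta+\rho))\,e^{\langle w(\lambda+\eta+\rho),\xi\rangle}.\]
As $n\to\infty$, only the cosets of $1$ and of the $i$th simple reflection contribute to the leading term. All the positive coroots other than the $i$th simple one are non--zero on $\rho'$. It follows that, for $\eta\in P$ with $\eta_i\geq0$,
\[\lim_{n\to\infty}\frac{d(\lambda+\eta)}{d(\lambda)}=\chi_\eta(e^\xi),\qquad\text{where}\quad\chi_\eta=\sum_{a=0}^{\eta_i}e^{\eta-a\alpha_i}.\]
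Let $\ch_tX$ be the part of $\ch X$ supported on $\hgt_i=t$. For $\eta\in\{0,\vp_i\}$ and large $n$, \eqref{eq:PRV} reduces to the Clebsch--Gordan rule for $\mathfrak{sl}_2$, so that
\[\sum_{\hgt_i(\nu)=t}\dim S_{\lambda+\eta}(X)_\nu\,\chi_{\eta+\nu}=\ch_tX\cdot\chi_\eta.\]
Thus $\mathsf p_{\lambda+\eta}(\hgt_i=t)$ tends to $\ch_tX(e^\xi)/d(X)$, for both values of $\eta$.
\end{pf}

\subsection{Proof of Theorem \ref{ss:unitary}}

Suppose that $w_i=0$, and write $\vp=\vp_i$, $\alpha=\alpha_i$. Since $p_1,p_2$ are orthogonal projections, $p_1p_2=0$ on $D(\vp,\vp,\vp)$. By Proposition \ref{ss:lines} (1), the same holds on $D(\vp,\mu,\vp)$ whenever $\mu_i=1$.

Let $X$ be the dual of $V_\vp$, whose lowest weight is $-\vp$. Apply \S\ref{ss:coupling} with $\kappa=\vp$ and $\lambda=n\rho'$, for large $n$. We claim that
\[\mathsf q(\nu',-\vp)=0\qquad\text{if}\quad\hgt_i(\nu')=\hgt_i(-\vp).\]
The weights of $X$ in question are $-\vp$ and $-\vp+\alpha$. The first does not contribute, because $\lambda-\vp$ is not dominant. For the second, set $\mu=\lambda-\vp+\alpha$, so that $\mu_i=1$. We have to show that the composition
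\[V_\lambda\longrightarrow V_\mu\ten V_\vp\longrightarrow X\ten V_\lambda\ten V_\vp\xrightarrow{1\ten m}X\ten V_{\lambda+\vp}\]
vanishes. By Frobenius reciprocity, it corresponds to a composition
\[V_\vp\ten V_\lambda\longrightarrow V_\vp\ten V_\mu\ten V_\vp\longrightarrow V_\lambda\ten V_\vp\xrightarrow{m}V_{\lambda+\vp}.\]
Since $\lambda=\mu+\vp-\alpha$, the first arrow lands in the image of $p_2$, and the second factors through $p_1$. The composition is therefore zero, which proves the claim.

The difference of the two means in Lemma \ref{ss:wall} is then
\[\sum_{\nu',\nu}\mathsf q(\nu',\nu)\hgt_i(\nu'-\nu)\geq\mathsf p_{\lambda+\vp}(-\vp)=\frac{d(\lambda)}{d(X)d(\lambda+\vp)}\geq\frac1{d(X)^2}.\]
This contradicts that lemma. Hence $\C$ is non--degenerate, and Theorem \ref{ss:main} applies.

It remains to see that $q$ may be taken to be positive. For unit vectors $z_k$, the matrices $G_N$ of \S\ref{ss:lines} are Gram matrices, and are therefore positive definite. The smallest eigenvalue of $G_N$ is $1-2\sqrt{w_i}\cos(\pi/N)$, so $0<w_i\leq1/4$. By \eqref{eq:w}, $s_i>0$ for all $i$. \qed

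\end{document}
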